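\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\CP}{\mathscr{P}}
\newcommand{\CG}{\mathscr{G}}
\newcommand{\CW}{\mathscr{W}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title{Phase states are no harder to learn than to recognize}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

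\begin{abstract}
We give a polynomial-time quantum algorithm which learns an $n$-qubit binary phase state of fixed degree $d$ from the optimal number $O(n^{d-1})$ of copies. This answers a question of Arunachalam, Bravyi, Dutt and Yoder. For $d\ge 3$ we also prove that, with a smaller constant multiple of $n^{d-1}$ copies, no measurement can tell a random such state from a Haar random state. So testing needs $\Theta(n^{d-1})$ copies too. The proof shows that the Reed--Muller code of length $2^n$ and degree $n-d-1$ corrects $\Omega(n^{d-1})$ random errors, which is optimal up to the constant.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\F$ be the field with two elements and let $f:\F^n\to\F$ be a polynomial function of degree at most $d$. The \emph{phase state} of $f$ is the unit vector
\[
\ket{\psi_f}=2^{-n/2}\sum_{x\in\F^n}(-1)^{f(x)}\ket{x}\ .
\]
These are the hypergraph states: multiply controlled $Z$ gates produce them from the uniform superposition. Keep $d$ fixed and let $n$ grow. Given copies of an unknown state, we can try to \emph{learn} $f$, on the promise that the state is some $\ket{\psi_f}$. More modestly, we can try to \emph{test} whether the state has that form at all.

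For $d=2$ we are dealing with stabilizer states, and the two tasks differ sharply. Learning takes $\Theta(n)$ copies and polynomial time (see \cite{Montanaro}, and \cite{CCLW} for the optimal number of copies), while a constant number of copies is enough for a test \cite{GNW}.

For general $d$, Arunachalam, Bravyi, Dutt and Yoder \cite{ABDY} proved that learning takes $\Theta(n^d)$ copies when they are measured one at a time, and $\Theta(n^{d-1})$ when they can be measured jointly. Their algorithm for the first bound runs in polynomial time. For the second they used the pretty good measurement, and asked whether polynomial time is possible there as well. Later work \cite{AAGW,ZL} analyses the number of copies which that measurement needs for wider families of states. Theorem~\ref{learn} below answers the question: $O(n^{d-1})$ copies and $O(n^{3d-2})$ gates suffice. The algorithm applies one reversible classical computation and then measures in the Hadamard basis.

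As for testing, Alrabiah, Arunachalam, Grewal and Wright \cite{AAGW} recently showed that a test needs at least as many copies as the number of random errors which the dual Reed--Muller code can correct. The best estimate of that number known to me is due to Abbe, Shpilka and Wigderson \cite{ASW}; also see \cite{SSV}. It has order $n^{\lfloor (d-1)/2\rfloor}$, roughly the square root of what sphere packing permits. Thus the complexity of testing lay somewhere between $n^{\lfloor (d-1)/2\rfloor}$ and $n^{d-1}$.

Most of this paper goes into closing that gap. Theorem~\ref{main} says that, for $d\ge3$ and a suitable $c>0$, a random list of $cn^{d-1}$ points of $\F^n$ is almost always determined, up to reordering, by its moments of degree at most $d$. It follows that the phase states of degree $d$ form an approximate state design of order $cn^{d-1}$. So a constant factor in the number of copies separates two extremes: on one side no measurement detects any structure, and on the other an efficient measurement recovers all of $f$. The consequence for Reed--Muller codes is drawn in the last section, which also says what remains open.

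\section{Review of phase states}

Write $\CP_d(n)$ for the vector space of functions $\F^n\to\F$ of degree at most $d$. The squarefree monomials of degree at most $d$ form a basis. We use the standard fact that a nonzero member of $\CP_d(n)$ takes the value $1$ on at least a fraction $2^{-d}$ of $\F^n$; see \cite{MS}. Adding a constant to $f$ changes only the sign of $\ket{\psi_f}$, so for learning we assume $f(0)=0$.

Basis vectors for $t$ copies are indexed by $t\times n$ matrices $X$ over $\F$. If the rows of $X$ are $x_1,\dots,x_t$, put $f(X)=\sum_jf(x_j)$. Then
\begin{equation}\label{copies}
\ket{\psi_f}^{\otimes t}=2^{-nt/2}\sum_X(-1)^{f(X)}\ket{X}\ .
\end{equation}
For matrices of the same shape, write $X\approx X'$ when $f(X)=f(X')$ for all $f$ of degree at most $d$. Certainly this holds when $X'$ is obtained by permuting the rows of $X$. The relation is preserved by deleting a row common to both matrices, and by multiplying both on the right by any matrix.

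For column vectors $u_1,\dots,u_d$ of equal length, put
\[
\langle u_1,\dots,u_d\rangle=\sum_j u_{1j}\cdots u_{dj}\ .
\]

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] If $X\approx X'$ then the $d$-linear form $\langle-,\dots,-\rangle$ vanishes on the subspace $\{(Xz,X'z):z\in\F^n\}$ of $\F^{2t}$.
\item[(ii)] For $f$ uniform in $\CP_d(n)$,
\[
\Ex_f\,\bigl(\ket{\psi_f}\bra{\psi_f}\bigr)^{\otimes t}=2^{-nt}\sum_{X\approx X'}\ket{X}\bra{X'}\ .
\]
\end{itemize}
\end{lemma}
\begin{proof}
A product of $d$ linear functions has degree at most $d$, which gives (i). For (ii), use \eqref{copies} and note that $f\mapsto f(X)+f(X')$ is a linear functional which is zero precisely when $X\approx X'$.
\end{proof}

\begin{example}\label{quadratic}
Let $d=2$ and let $M$ be the $4\times4$ matrix with zeros on the diagonal and ones elsewhere. Then $M^{\mathsf T}M=1$, so $X\approx MX$ for every $X$ with four rows. This is why degree $2$ must be excluded from Section~\ref{mainsection}.
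\end{example}

\section{Triangularity and learning}

If the sign in \eqref{copies} were a linear function of $X$, Hadamard gates would reveal its coefficients. We shall permute the basis, in a way which does not depend on $f$, so that the sign becomes linear almost everywhere.

Two earlier ideas should be acknowledged. Bacon, Childs and van Dam \cite{BCvD} implement pretty good measurements by parametrizing the solutions of a system of equations. The grouping of monomials by their last variable is used by Zhou and Leditzky \cite{ZL} to estimate sample complexity.

In this section $1\le d\le n$ are arbitrary. Each $f\in\CP_d(n)$ with $f(0)=0$ is uniquely of the form
\[
f(\xi_1,\dots,\xi_n)=\sum_{i=1}^n\xi_i\,g_i(\xi_1,\dots,\xi_{i-1})\ ,\qquad g_i\in\CP_{d-1}(i-1)\ .
\]
Put $r_i=\dim\CP_{d-1}(i-1)$ and
\[
r=r_n=\sum_{j<d}\binom{n-1}{j}\ .
\]
Take $t\ge r$. Let $\gamma_i\in\F^{r_i}$ be the coefficient vector of $g_i$, and let $\Gamma_f$ be the $t\times n$ matrix whose $i$th column is $\gamma_i$ followed by zeros.

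Let $A_i(X)$ be the $r_i\times t$ matrix which lists the values, at the rows of $X$, of the monomials of degree at most $d-1$ in the first $i-1$ variables. It depends only on the first $i-1$ columns of $X$. If $y_1,\dots,y_n$ are the columns of $X$ then
\begin{equation}\label{triangular}
f(X)=\sum_{i=1}^n\gamma_i^{\mathsf T}A_i(X)\,y_i\ .
\end{equation}
We use a dot for the entrywise inner product of matrices.

\begin{lemma}\label{linearize}
There is a permutation $\pi$ of the set of $t\times n$ matrices such that
\[
f(X)=\Gamma_f\cdot\pi(X)
\]
for all $f$ as above and all $X$ with $\rk A_n(X)=r$. The unitary $\ket X\mapsto\ket{\pi(X)}$ has a uniform circuit of $O(nt^3)$ reversible classical gates, with all ancillas returned to zero.
\end{lemma}
\begin{proof}
If the rows of $A_i(X)$ are independent, complete them to an invertible $t\times t$ matrix $B_i(X)$ by appending the unit vectors of the non-pivot columns found by Gaussian elimination. Otherwise put $B_i(X)=1$. Let $\pi(X)$ have $i$th column $B_i(X)y_i$. Since $B_i(X)$ depends only on $y_1,\dots,y_{i-1}$, the columns of $X$ can be recovered from $\pi(X)$ in order. So $\pi$ is a permutation.

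The rows of each $A_i(X)$ are among the rows of $A_n(X)$. If the latter are independent then every $B_i(X)$ begins with $A_i(X)$, and the required equation is \eqref{triangular}.

For the circuit, treat the columns in the order $i=n,\dots,1$, so that $y_1,\dots,y_{i-1}$ are still available at stage $i$. Compute $B_i$ and $B_i^{-1}$ reversibly in a workspace. Add $B_iy_i$ to an empty register, use $B_i^{-1}$ and that register to clear $y_i$, and swap the two registers. Then undo the computation of $B_i$ and $B_i^{-1}$. Each stage takes $O(t^3)$ gates.
\end{proof}

\begin{theorem}\label{learn}
For $0<\varepsilon<1$, put $t=2^{d-1}(r+\lceil\log_2(4/\varepsilon)\rceil)$. There is a uniform quantum circuit with $O(nt^3)$ gates which, for every $f\in\CP_d(n)$ with $f(0)=0$, takes $\ket{\psi_f}^{\otimes t}$ as input and returns $f$ with probability at least $1-\varepsilon$. For fixed $d$ and $\varepsilon$, it uses $O(n^{d-1})$ copies and $O(n^{3d-2})$ gates.
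\end{theorem}
\begin{proof}
Apply $\pi$, apply a Hadamard gate to each of the $nt$ qubits, and measure. Return the polynomial whose coefficient vector $\gamma_i$ consists of the first $r_i$ entries of column $i$ of the outcome.

Let $\delta$ be the fraction of matrices $X$ with $\rk A_n(X)<r$. By \eqref{copies} and Lemma~\ref{linearize}, the amplitude of the outcome $\Gamma_f$ is
\[
2^{-nt}\sum_X(-1)^{f(X)+\Gamma_f\cdot\pi(X)}\ \ge\ 1-2\delta\ .
\]
So we succeed with probability at least $1-4\delta$. Now $\rk A_n(X)<r$ means that some nonzero member of $\CP_{d-1}(n-1)$ vanishes at $t$ independent uniform points. Hence
\[
\delta\le2^r(1-2^{1-d})^t\le 2^{\,r-t/2^{d-1}}\le\varepsilon/4\ .\qedhere
\]
\end{proof}

\begin{remark}
The bound $1-4\delta$ holds for every $t\ge r$. For fixed $d\ge2$, the erasure theorem of \cite{ASW} for Reed--Muller codes of low rate says that $(1+o(1))r$ uniform points determine all members of $\CP_{d-1}(n-1)$ with probability $1-o(1)$. So our circuit succeeds with probability $1-o(1)$ using $(1+o(1))n^{d-1}/(d-1)!$ copies. On the other hand, $2^m$ equally likely states in a space of dimension $2^{nt}$ can be identified with probability at most $2^{nt-m}$. So every learner needs $(1-o(1))n^{d-1}/d!$ copies.
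\end{remark}

\section{Preliminaries on multilinear forms}

Let $\Omega$ be a finite-dimensional vector space over $\F$ with a subspace $L$. The \emph{bias on $L$} of an $e$-linear form $\Lambda$ on $\Omega$ is
\[
\bias_L\Lambda=\Ex_{u_1,\dots,u_e\in L}(-1)^{\Lambda(u_1,\dots,u_e)}\ .
\]
Averaging first over $u_1$, we see that this is the probability that the functional $\Lambda(-,u_2,\dots,u_e)$ vanishes on $L$. In particular it is nonnegative. Its negative logarithm is the analytic rank of Gowers and Wolf \cite{GW}. The first lemma is a form of a familiar property of bias; compare \cite{Lovett}.

\begin{lemma}\label{average}
Let $\Lambda$ be $e$-linear and $\Xi$ be $(e-1)$-linear on $\Omega$, where $e\ge2$. If $u$ is uniform in a coset of $L$ then
\[
\Ex_u\bias_L\bigl(\Lambda(u,-,\dots,-)+\Xi\bigr)\le\bias_L\Lambda\ .
\]
\end{lemma}
\begin{proof}
Fix $u_2,\dots,u_e\in L$. The average over $u$ of $(-1)^{\Lambda(u,u_2,\dots,u_e)+\Xi(u_2,\dots,u_e)}$ is $\pm1$ if $\Lambda(-,u_2,\dots,u_e)$ vanishes on $L$, and is $0$ otherwise.
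\end{proof}

We need to know that forms of small bias are very unlikely to vanish on a grid of random vectors.

\begin{proposition}\label{grid}
Let $e\ge1$ and $h\ge16$ be integers, and let $a\ge2\cdot8^e$ be real. Suppose $\CW$ is a vector space of $e$-linear forms on $\Omega$ such that
\begin{itemize}
\item[(i)] $\dim\CW\ge a/h^{e-1}$;
\item[(ii)] $\bias_L\Lambda\le2^{-a}$ for all nonzero $\Lambda\in\CW$.
\end{itemize}
Let $u_{p,i}$, for $1\le p\le e$ and $1\le i\le h$, be independent random vectors, each uniform in some coset of $L$. Then the probability that
\[
\Lambda(u_{1,i_1},\dots,u_{e,i_e})=0\quad\text{for all }\Lambda\in\CW\text{ and all }i_1,\dots,i_e
\]
is at most $e\,2^{-ah/8^e}$.
\end{proposition}
\begin{proof}
Use induction on $e$. If $e=1$ then, by (ii), restriction to $L$ is injective on $\CW$. So the probability is at most $2^{-h\dim\CW}\le2^{-ah}$.

Let $e\ge2$. On passing to a subspace, we can suppose that $\CW$ has dimension $m=\lceil a/h^{e-1}\rceil$. Note that $m\le a/16+1\le a/8$. We build a space $\CW'$ of $(e-1)$-linear forms whose nonzero members all have bias at most $2^{-a/2}$ on $L$. Begin with $\CW'=0$ and examine $u=u_{1,i}$ for $i=1,\dots,h$ in turn. If already $\dim\CW'\ge a/8$, do nothing. Otherwise call the step a \emph{success} when
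\[
\bias_L\bigl(\Lambda(u,-,\dots,-)+\Xi\bigr)\le2^{-a/2}\quad\text{for all }0\ne\Lambda\in\CW\text{ and }\Xi\in\CW'\ ,
\]
and a \emph{failure} when not. After a success, enlarge $\CW'$ by all the forms $\Lambda(u,-,\dots,-)$ with $\Lambda\in\CW$. The zero form has bias $1$, so this raises the dimension by exactly $m$.

By Lemma~\ref{average}, Markov's inequality and the union bound, a step fails with probability at most $2^{m+a/8}2^{-a/2}\le2^{-a/4}$, whatever happened earlier. So the probability of $h/2$ or more failures is at most $2^h2^{-ah/8}\le2^{-ah/16}$. With fewer failures we finish with
\[
\dim\CW'\ge\min\{a/8,\ mh/2\}\ge(a/8)/h^{e-2}\ .
\]
Then $\CW'$ satisfies the hypotheses with $e-1$ and $a/8$ in place of $e$ and $a$. It is independent of the vectors $u_{p,i}$ with $p\ge2$, and the event in the statement forces all its members to vanish on the grid of those vectors. The total probability is therefore at most
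\[
2^{-ah/16}+(e-1)2^{-ah/8^e}\le e\,2^{-ah/8^e}\ .\qedhere
\]
\end{proof}

\begin{definition}
For a square matrix $M$, let $\tau(M)$ be the largest $\tau\ge0$ for which there are a set $I$ of $\tau$ rows, and two disjoint sets $J_1,J_2$ of $\tau$ columns, such that both submatrices $M[I,J_1]$ and $M[I,J_2]$ are invertible.
\end{definition}

For invertible $M$, this number controls both the distance from a permutation matrix and the failure to preserve $\langle-,\dots,-\rangle$.

\begin{lemma}\label{dichotomy}
Let $M$ be an invertible $k\times k$ matrix over $\F$, and put $L=\{(y,My):y\in\F^k\}$.
\begin{itemize}
\item[(i)] There is a permutation matrix $P$ with $\rk(M+P)\le6\tau(M)$.
\item[(ii)] For $d\ge3$, the bias on $L$ of the $d$-linear form $\langle-,\dots,-\rangle$ is at most $2^{-\tau(M)/2^d}$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $I,J_1,J_2$ of the maximum size $\tau=\tau(M)$, and put $J=J_1\cup J_2$.

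(i) Let $S$ be the span of the rows of $M$ in $I$ together with the unit row vectors indexed by $J$. Then $\dim S\le3\tau$. Take a row of $M$ outside $I$. By adding rows from $I$, we can change it to a vector $v_1$ which vanishes on $J_1$, and also to a vector $v_2$ which vanishes on $J_2$. Suppose each of $v_1,v_2$ had two or more nonzero entries outside $J$. Then there would be distinct $j_1,j_2\notin J$ with $v_1(j_1)=v_2(j_2)=1$. We could adjoin our row to $I$, $j_1$ to $J_1$, and $j_2$ to $J_2$, contrary to maximality.

So every row of $M$ is congruent modulo $S$ to zero or a unit vector. That is, $\rk(M+Q)\le3\tau$ for a matrix $Q$ with at most one nonzero entry in each row. As $\rk Q\ge k-3\tau$, at least $k-3\tau$ different unit vectors occur among the rows of $Q$. Altering at most $3\tau$ rows turns $Q$ into a permutation matrix $P$, as required.

(ii) Fix the first $d-2$ arguments $(y_p,My_p)$. Let $D$ be the diagonal matrix whose diagonal is the entrywise product of the $y_p$, and let $D'$ be formed likewise from the $My_p$. The bilinear form in the last two arguments has matrix $D+M^{\mathsf T}D'M$. So the bias is the expected value of $2^{-\rk(D+M^{\mathsf T}D'M)}$. Look only at the columns $j$ with $D_{jj}=0$. Since $M^{\mathsf T}$ is invertible, the rank is at least that of the submatrix of $M$ on those columns and the rows $i$ with $D'_{ii}=1$.

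Because $M[I,J_2]$ is invertible, the $2\tau$ functionals $y\mapsto y_j$ $(j\in J_1)$ and $y\mapsto(My)_i$ $(i\in I)$ are linearly independent. So the corresponding diagonal entries of $D$ and $D'$ are independent random bits, each equal to $1$ with probability $2^{2-d}\le\frac12$. Condition on the entries $D'_{ii}$ for $i\in I$, and suppose $q$ of them are $1$. Choose $q$ columns in $J_1$ which form an invertible submatrix with those $q$ rows. The rank is at least the number of chosen columns with $D_{jj}=0$, so the conditional expectation is at most $(3/4)^q$. Finally,
\[
\Ex\,(3/4)^q=(1-2^{-d})^\tau\le2^{-\tau/2^d}\ .\qedhere
\]
\end{proof}

\section{Main theorem}\label{mainsection}

From now on $d\ge3$ is fixed and $n$ is sufficiently large in terms of $d$. All implied constants depend only on $d$.

We want to show that $X\approx X'$ usually forces $X'$ to be a row permutation of $X$. There are far too many candidates $X'$ for a union bound. Instead we shall find that $X'$ must be the image of $X$ under one of a short list of affine maps, and then show that each map on the list is very unlikely to preserve the moments of $X$. Both estimates are expressed in terms of one measure of size.

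Put $\lambda=n^{d-2}$. For a matrix $V$ and a set $E$ of row indices, write $V_E$ for the submatrix on the rows in $E$, and $V_{\bar E}$ for the submatrix on the other rows. Define
\[
\norm V=\min_E\bigl(|E|+\lambda\rk V_{\bar E}\bigr)\ .
\]
This is at most the number of rows, and is zero only for $V=0$. If the columns of $V$ are split into blocks then $\norm V$ is at most the sum of the values on the blocks: take the union of the minimizing sets $E$.

\begin{lemma}\label{unlikely}
There is a constant $0<\kappa\le1$, depending only on $d$, with the following properties.
\begin{itemize}
\item[(i)] Let $V$ be a $t\times n$ matrix with $\norm V\ge\sqrt n$. For a uniform $t\times n$ matrix $X$,
\[
\Pr[X\approx X+V]\le2^{-\kappa n\norm V}\ .
\]
\item[(ii)] Let $k\le n^{d-1}$ and $n/2\le n'\le n$. Let $M$ be an invertible $k\times k$ matrix with $\tau(M)\ge n^{1/3}$, and let $W$ be a $k\times n'$ matrix. For a uniform $k\times n'$ matrix $Y$,
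\[
\Pr[Y\approx MY+W]\le2^{-\kappa n\tau(M)}\ .
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Split the columns into $d$ blocks, each of size at least $h=\lfloor n/d\rfloor$. Put $\nu=\norm V/d$. Some block $V_0$ of $V$ has $\norm{V_0}\ge\nu$. Let $X_0$ be the corresponding block of $X$. Call a vector $z$ \emph{light} when $V_0z$ has Hamming weight less than $\nu/10$.

We first find a large subspace in which only $0$ is light. Put $q=\lceil\nu/(2\lambda)\rceil$. After the deletion of fewer than $\nu/2$ rows, $V_0$ still has rank at least $q$. So we can greedily choose $\ell$ disjoint sets, each of $q$ linearly independent rows, with $\ell q\ge\nu/2$. For uniform $z$, the weight $w_i$ of $V_0z$ on the $i$th set is a sum of $q$ independent fair bits. By convexity,
\[
\Ex\,2^{-(w_1+\dots+w_\ell)/\ell}\le\frac1\ell\sum_i\Ex\,2^{-w_i}=(3/4)^q\ .
\]
If $z$ is light then $(w_1+\dots+w_\ell)/\ell<q/5$. So the light vectors have density at most $2^{q/5}(3/4)^q\le2^{-q/5}$. Let $K$ be maximal among subspaces with no nonzero light vector. Every coset of $K$ contains a light vector, whence
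\[
\dim K\ge q/5\ge\nu/(10\lambda)\ .
\]

Now condition on $X_0$. Let $L$ be the diagonal of $\Omega=\F^t\oplus\F^t$. For $z\in K$, consider the $(d-1)$-linear form
\[
\Lambda_z=\bigl\langle(X_0z,\ X_0z+V_0z),-,\dots,-\bigr\rangle
\]
on $\Omega$, which depends linearly on $z$. Its value at $(y_1,y_1),\dots,(y_{d-1},y_{d-1})$ is $\langle V_0z,y_1,\dots,y_{d-1}\rangle$. For $z\neq0$ it follows that
\[
\bias_L\Lambda_z\le(1-2^{2-d})^{\nu/10}\le2^{-a}\ ,\qquad\text{where }a=\frac{\nu}{10}\Bigl(\frac hn\Bigr)^{d-2}\ .
\]
In particular $z\mapsto\Lambda_z$ is injective, and its image has dimension at least $\nu/(10\lambda)=a/h^{d-2}$. In the other $d-1$ blocks, the pairs of corresponding columns of $X$ and $X+V$ are independent, and each is uniform in a coset of $L$. If $X\approx X+V$ then every $\Lambda_z$ vanishes on them, by Lemma~\ref{basic}(i). Proposition~\ref{grid} with $e=d-1$ bounds the probability by $2^{-\Omega(n\norm V)}$.

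(ii) Put $h=\lfloor n'/d\rfloor$ and
\[
a=\tau(M)\min\{2^{-d},\ (h/n)^{d-1}\}\ .
\]
Then $a\le h^{d-1}$ because $\tau(M)\le n^{d-1}$. The pairs of corresponding columns of $Y$ and $MY+W$ are independent, and each is uniform in a coset of the graph $L$ of $M$. By Lemma~\ref{dichotomy}(ii), we can apply Proposition~\ref{grid} with $e=d$ to the one-dimensional space spanned by $\langle-,\dots,-\rangle$, using $d$ disjoint blocks of $h$ columns. Together with Lemma~\ref{basic}(i), this gives the bound $2^{-\Omega(n\tau(M))}$.
\end{proof}

We can now fix the remaining constants:
\[
\theta=\frac{\kappa}{12}\ ,\qquad\eta=\frac{\kappa\theta}{7}\ ,\qquad c=\frac{(\eta/8)^{d-1}}{(d-1)!}\ .
\]
Note that $c\le\eta/2$. For the rest of the paper, $1\le t\le cn^{d-1}$ and $b=\lfloor\eta n\rfloor$.

\begin{definition}
A $t\times n$ matrix $X$ is \emph{general} when
\begin{itemize}
\item[G1.] every family of at most $\sqrt n$ of its rows is linearly independent;
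\item[G2.] evaluation at the rows of $X$ maps the polynomials of degree at most $d-1$ in the first $b$ variables onto $\F^t$.
\end{itemize}
\end{definition}

A general matrix has distinct rows, and it stays general when they are permuted. Sharper versions of the estimate for G2 in the next lemma can be found in \cite{ASW}.

\begin{lemma}\label{mostgeneral}
A uniform $t\times n$ matrix is general with probability $1-2^{-\Omega(n)}$.
\end{lemma}
\begin{proof}
The probability that some nonempty set of at most $\sqrt n$ rows has sum zero is at most $(t+1)^{\sqrt n}2^{-n}$. This deals with G1.

For $z\in\F^b$, let $\phi(z)$ list the values at $z$ of the monomials of degree at most $d-1$. Condition G2 says that the vectors $\phi(z_1),\dots,\phi(z_t)$ are independent, where $z_j$ consists of the first $b$ entries of row $j$. Given $z_1,\dots,z_{j-1}$, let $S$ be the set of $z$ for which $\phi(z)$ lies in the span of $\phi(z_1),\dots,\phi(z_{j-1})$. Put $m=\lfloor b/4\rfloor$. The Sauer--Shelah lemma \cite{Sauer} says that a subset of $\F^b$ with more than $\sum_{i<m}\binom bi$ elements projects onto $\F^m$ for some choice of $m$ coordinates. If $S$ did so then $\phi(S)$ would span a space of dimension at least $\binom m{d-1}$, which exceeds $t$ by the choice of $c$. Therefore $|S|\le\sum_{i<m}\binom bi\le2^{0.82b}$. So G2 fails with probability at most $t\,2^{-0.18b}$.
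\end{proof}

Very small differences are excluded by the classical uniqueness argument for a sum of cubes of independent vectors, usually credited to Jennrich \cite{Harshman}.

\begin{lemma}\label{small}
If $X\approx X'$ are general and $\norm{X+X'}\le\sqrt n$ then $X'$ is a row permutation of $X$.
\end{lemma}
\begin{proof}
Since $\lambda>\sqrt n$, the matrices agree outside a set $E$ of at most $\sqrt n$ rows, and $X_E\approx X'_E$. As $d\ge3$, every linear functional $\ell$ on $\F^n$ satisfies
\[
\sum_{j\in E}\ell(x_j)\,x_j^{\mathsf T}x_j=\sum_{j\in E}\ell(x'_j)\,x_j'^{\mathsf T}x'_j\ .
\]
By G1, the rank of each side is its number of nonzero terms. Given $j\in E$, choose $\ell$ to be $1$ on $x_j$ and $0$ on the other rows of $X_E$. Then $x_j^{\mathsf T}x_j=x_i'^{\mathsf T}x'_i$ for some $i\in E$, and comparison of diagonals gives $x_j=x'_i$. So the $|E|$ distinct rows of $X_E$ all occur in $X'_E$.
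\end{proof}

Here is the promised list of affine maps. The point is that the relation $X\approx X'$ is linear in any one column, so a few columns almost determine how all the others transform.

\begin{lemma}\label{list}
For each integer $1\le\mu\le t$ there is a list of at most $2^{6\eta n\mu}$ tuples $(E,U,V^\circ,M,W)$, in which
\begin{itemize}
\item $E$ is a set of row indices, and $U$ is a subspace of $\F^n$ of dimension at most $n/2$,
\item $V^\circ$ is a matrix whose rows are indexed by $\bar E$ and lie in $U$,
\item $M$ is an invertible $|E|\times|E|$ matrix, and $W$ is an $|E|\times n$ matrix,
\end{itemize}
with the following property. Whenever $X\approx X'$ are general and $\norm{X+X'}=\mu$, some tuple on the list satisfies
\begin{equation}\label{affine}
X'_{\bar E}=X_{\bar E}+V^\circ\ ,\qquad X'_E=MX_E+W\ .
\end{equation}
\end{lemma}
\begin{proof}
We construct a tuple from $(X,X')$ and then count the possible results. Choose $E$ attaining the minimum in the definition of $\norm{X+X'}$. Put $V^\circ=(X+X')_{\bar E}$ and let $U$ be its row space. With $k=|E|$ and $s=\dim U$, we have $k+\lambda s=\mu$. Hence $s\le t/\lambda\le cn$, so that $s\le b$ and $s\le n/2$.

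Choose an invertible $n\times n$ matrix $C$, depending only on $U$, whose first $n-s$ columns annihilate $U$ and whose first $b-s$ columns are supported on the first $b$ coordinates. This is possible since the vectors with both properties form a space of dimension at least $b-s$. Put $Y=X_EC$ and $Y'=X'_EC$. In their first $n-s$ columns, $XC$ and $X'C$ have the same rows outside $E$. So the first $n-s$ columns of $Y$ and of $Y'$ form matrices related by $\approx$.

Let $A$ be the matrix with $k$ columns which lists the values, at the rows of $Y$, of the monomials of degree at most $d-1$ in the first $b-s$ variables. Form $A'$ from $Y'$ in the same way. If $y,y'$ are the $i$th columns of $Y,Y'$, where $i\le n-s$, then the last paragraph gives
\begin{equation}\label{relation}
Ay=A'y'\ .
\end{equation}
The polynomials in $b-s$ independent linear functions on $\F^b$ have codimension at most $s\sum_{j\le d-2}\binom{b-1}{j}\le sb^{d-2}$ in $\CP_{d-1}(b)$. So G2 implies that each of $\ker A$ and $\ker A'$ has dimension at most
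\[
sb^{d-2}\le\eta\lambda s\le\eta\mu\ .
\]

In the space of all solutions $(y,y')$ of \eqref{relation}, choose a complement to $\ker A\oplus\ker A'$. Both projections to $\F^k$ are injective on this complement. So it is the graph of an isomorphism between two subspaces of $\F^k$, which we extend to an invertible matrix $M$. Make these choices depend only on $A$ and $A'$. Every solution of \eqref{relation} has $y'+My$ in the space
\[
Z=M(\ker A)+\ker A'\ ,\qquad\dim Z\le2\eta\mu\ .
\]
Put $W=X'_E+MX_E$. Then \eqref{affine} holds, and the first $n-s$ columns of $WC=Y'+MY$ lie in $Z$.

Now count. Since $ns\le\lambda s\le\mu$, the choices of $s$, $E$ and $U$ number at most $(\mu+1)t^\mu2^{\mu}\le2^{\eta n\mu}$. Once they are fixed, there are
\begin{itemize}
\item at most $2^{ts}$ choices for $V^\circ$;
\item at most $2^{2kb}\le2^{2\eta n\mu}$ choices for the first $b-s$ columns of $Y$ and $Y'$, and these determine $A$, $A'$, $M$ and $Z$;
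\item then at most $2^{2\eta n\mu+ks}$ choices for $WC$, and so for $W$.
\end{itemize}
Finally $ts+ks\le2ts\le2cn\lambda s\le\eta n\mu$. The product is at most $2^{6\eta n\mu}$.
\end{proof}

\begin{theorem}\label{main}
For each $d\ge3$ there is $c>0$ such that the following holds for large $n$ and $1\le t\le cn^{d-1}$. There is a set $\CG$ of $t\times n$ matrices with distinct rows, closed under row permutations and containing all but a fraction $2^{-\Omega(n)}$ of all $t\times n$ matrices, such that $X,X'\in\CG$ satisfy $X\approx X'$ if and only if $X'$ is a row permutation of $X$.
\end{theorem}
\begin{proof}
Call a general matrix $X$ \emph{ambiguous} when $X\approx X'$ for some general $X'$ which is not a row permutation of $X$. Let $\CG$ consist of the general matrices which are not ambiguous. By Lemma~\ref{mostgeneral}, we need only bound the probability that a uniform $X$ is ambiguous.

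Given such $X$ and $X'$, permute the rows of $X'$ so that $\mu=\norm{X+X'}$ is as small as possible. By Lemma~\ref{small}, $\sqrt n<\mu\le t$. Some tuple on the list of Lemma~\ref{list} for $\mu$ satisfies \eqref{affine}. Fix $\mu$ and the tuple. We claim that $X$ is ambiguous by way of these data with probability at most $2^{-\kappa\theta n\mu}$.

Suppose first that $\tau(M)\ge\theta\mu$; in particular $\tau(M)\ge n^{1/3}$. Let $C_0$ be a matrix whose columns form a basis of the annihilator of $U$. Then $XC_0\approx X'C_0$, and these matrices agree outside $E$. So
\[
X_EC_0\approx M(X_EC_0)+WC_0\ .
\]
The matrix $X_EC_0$ is uniform and has at least $n/2$ columns. The claim follows from Lemma~\ref{unlikely}(ii).

Suppose instead that $\tau(M)<\theta\mu$. By Lemma~\ref{dichotomy}(i), write $M=P+R$ with $P$ a permutation matrix and $\rk R\le6\theta\mu$. Applying $P^{-1}$ to the rows of $X'$ in $E$ produces $X+V$, where
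\[
V_{\bar E}=V^\circ\ ,\qquad V_E=P^{-1}(RX_E+W)\ .
\]
The columns of $RX_E$ lie in the image of $R$. So $V$ belongs to a set of at most $2^{6\theta n\mu}$ matrices which depends only on the tuple. Moreover $X\approx X+V$, and $\norm V\ge\mu$ by the minimality of $\mu$. Apply Lemma~\ref{unlikely}(i) to each member $V$ of that set with $\norm V\ge\mu$. The probability is at most
\[
2^{6\theta n\mu}\,2^{-\kappa n\mu}=2^{-\kappa n\mu/2}\le2^{-\kappa\theta n\mu}\ .
\]
This proves the claim.

As $\kappa\theta=7\eta$, the probability that $X$ is ambiguous is at most
\[
\sum_{\mu>\sqrt n}2^{6\eta n\mu}\,2^{-7\eta n\mu}=2^{-\Omega(n^{3/2})}\ .\qedhere
\]
\end{proof}

The passage from Theorem~\ref{main} to quantum states uses the connection between testing and decoding found in \cite{AAGW}; for unrestricted $f$, compare \cite{BS}. We include the short argument.

\begin{corollary}\label{design}
Let $d\ge3$ and $t\le cn^{d-1}$. For $f$ uniform in $\CP_d(n)$ and $\ket\varphi$ a Haar random $n$-qubit state, the density matrices
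\[
\rho=\Ex_f\bigl(\ket{\psi_f}\bra{\psi_f}\bigr)^{\otimes t}\quad\text{and}\quad\sigma=\Ex_\varphi\bigl(\ket\varphi\bra\varphi\bigr)^{\otimes t}
\]
are at trace distance $2^{-\Omega(n)}$.
\end{corollary}
\begin{proof}
Put $N=2^n$. Let $\Pi$ be the projection onto the span of the $\ket X$ with $X\in\CG$, and let $1-\varepsilon$ be the density of $\CG$. With $P$ running over the $t\times t$ permutation matrices, Lemma~\ref{basic}(ii) and Theorem~\ref{main} give
\[
\Pi\rho\Pi=N^{-t}\sum_{X\in\CG}\sum_P\ket{PX}\bra X\ ,
\]
which has trace $1-\varepsilon$. On the other hand, $\sigma$ is the normalized projection onto the symmetric subspace:
\[
\sigma=\frac1{N(N+1)\cdots(N+t-1)}\sum_X\sum_P\ket{PX}\bra X\ .
\]
So $\Pi\sigma\Pi=\alpha\,\Pi\rho\Pi$ where $1-t^2/N\le\alpha\le1$.

The gentle measurement lemma \cite{Winter} says that, if $\omega$ is a density matrix and $\Pi\omega\Pi$ has trace at least $1-\beta$, then $\omega-\Pi\omega\Pi$ has trace norm at most $\sqrt{8\beta}$. Hence $\rho-\sigma$ has trace norm at most
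\[
\sqrt{8\varepsilon}+t^2/N+\sqrt{8(\varepsilon+t^2/N)}=2^{-\Omega(n)}\ .\qedhere
\]
\end{proof}

By a \emph{test} for degree $d$ we mean a measurement on copies of an $n$-qubit state which accepts every $\ket{\psi_f}$, $f\in\CP_d(n)$, with probability at least $2/3$, and rejects with probability at least $2/3$ every state $\ket\varphi$ satisfying $|\langle\varphi|\psi_f\rangle|^2\le1/2$ for all such $f$.

\begin{corollary}\label{test}
For fixed $d\ge3$, the least number of copies used by a test for degree $d$ is $\Theta(n^{d-1})$. This order is attained in polynomial time.
\end{corollary}
\begin{proof}
For the upper bound, run the circuit of Theorem~\ref{learn} with $\varepsilon=1/10$. Whatever the input, it returns some $g\in\CP_d(n)$. Measure two further copies with the projection onto $\ket{\psi_g}$, and accept if both pass. A phase state is accepted with probability at least $9/10$, and a state which should be rejected is accepted with probability at most $1/4$.

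For the lower bound, a Haar random state has squared overlap greater than $1/2$ with a given unit vector with probability $2^{1-N}$, where $N=2^n$. There are only $2^{O(n^d)}$ phase states of degree $d$. So a test accepts copies of a Haar random state with probability at most $1/3+o(1)$, while it accepts copies of a random phase state with probability at least $2/3$. By Corollary~\ref{design}, it uses more than $cn^{d-1}$ copies.
\end{proof}

\section{Random errors in Reed--Muller codes}

The Reed--Muller code $\CP_{n-d-1}(n)$ has length $N=2^n$, minimum distance $2^{d+1}$, and dual code $\CP_d(n)$; see \cite{MS}. So the syndrome of a set $S\subseteq\F^n$ of error positions is the functional $f\mapsto\sum_{x\in S}f(x)$ on $\CP_d(n)$. There are $2^{(1+o(1))n^d/d!}$ syndromes, from which it follows that no decoder can correct most sets of $t$ errors once $t$ exceeds $(1+o(1))n^{d-1}/d!$ (with $t\le N/2$). That order of magnitude is achieved.

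\begin{corollary}\label{RM}
Let $d\ge3$ and $t\le cn^{d-1}$. If a word of the code $\CP_{n-d-1}(n)$ is altered in a uniformly random set of $t$ positions then, with probability $1-2^{-\Omega(n)}$, it is the unique codeword nearest to the result.
\end{corollary}
\begin{proof}
The sets of rows of the matrices in $\CG$ form a family which contains all but a fraction $\varepsilon=2^{-\Omega(n)}$ of the $t$-element subsets of $\F^n$. By Theorem~\ref{main}, the members of this family have distinct syndromes. So each set outside the family shares its syndrome with at most one member. The number of sets outside the family which have at most $t$ elements is at most
\[
\varepsilon\binom Nt+\sum_{i<t}\binom Ni=\bigl(\varepsilon+O(t/N)\bigr)\binom Nt\ .
\]
Hence all but a fraction $2\varepsilon+O(t/N)$ of the $t$-element sets are the unique smallest set with their syndrome.
\end{proof}

\begin{remark}
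Three questions are not settled here. First, our constant $c$ is tiny, and I do not know whether Theorem~\ref{main} holds for every $c<1/d!$. Second, Corollary~\ref{RM} provides no fast decoder; the efficient decoder of \cite{SSV} handles a number of errors of order $n^{\lfloor(d-1)/2\rfloor}$. Third, \cite{ABDY} also asks about running time for qubit states whose phases are $q$th roots of unity with $q>2$. For those, \eqref{triangular} becomes a congruence modulo $q$ in vectors of zeros and ones, and the proof of Lemma~\ref{linearize} does not apply.
\end{remark}

\end{document}
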